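\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[text={6in,8.5in},centering]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thmA}{Main Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\bs}{bs}
\DeclareMathOperator{\Int}{int}
\newcommand{\epsi}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}
\title[Quantitative surgery and PL bordism]{Quantitative surgery and PL bordism without bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We show that simply connected surgery on an odd-dimensional triangulated manifold can be carried through the middle dimension at the cost of a polylogarithmic factor in the number of simplices.  It follows that a null-bordant oriented PL $5$-manifold, or a spin PL $7$-manifold, with $V$ simplices bounds a manifold with $O(V^{1+\epsi})$ simplices, with no assumption on the local geometry.  It also follows that bounded geometry triangulations of $S^4$ and $S^6$ extend to bounded geometry disks of almost linear size.  This settles, with the optimal exponent, the first two cases beyond dimension three of the relevant parity in two problems of Manin and Weinberger.  In every even dimension at least four, we obtain almost linear fillings whose total Betti number is minimal up to an additive constant.
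\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed triangulated PL manifold with $V$ simplices which is a boundary.  How many simplices does it take to fill it?  The question goes back to Gromov \cite{GrPC,GrQHT}, who suggested that in the smooth analogue the answer should be linear.

Almost linear bounds are known when the local geometry is bounded.  In the smooth category this is due to Chambers, Dotterrer, Manin and Weinberger \cite{CDMW}.  In the PL category, say that a complex has \emph{bounded geometry of type $L$} if no vertex lies in more than $L$ simplices.  Manin and Weinberger \cite{MW} proved that a null-bordant $k$-manifold of type $L$, oriented or not, has a filling of type $L'(k,L)$ with $O(V^{1+\epsi})$ simplices, for each $\epsi>0$.  They remove the hypothesis on $M$ in dimension $3$, improving on the quadratic bound of Costantino and Thurston \cite{CoTh}.  In higher dimensions they leave the case of arbitrary triangulations open, noting only that some computable bound exists.

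Here we solve this problem in dimension $5$, and for spin manifolds in dimension $7$.

\begin{thm} \label{thm:arb}
  Let $M$ be a closed oriented null-bordant PL $5$-manifold, or a closed spin PL $7$-manifold, equipped with any PL triangulation with $V$ simplices.  Then for every $\epsi>0$, $M$ is the boundary of an oriented triangulated PL manifold with at most $C(\epsi)V^{1+\epsi}$ simplices.
\end{thm}

A second problem raised in \cite[\S2.1]{MW} is to fill bounded geometry $k$-spheres by bounded geometry \emph{disks}.  The optimal size is denoted there by $F_k(V)$.  It is linear for $k \leq 2$ and at least quadratic for $k \equiv 7 \bmod 8$, and no upper bound is given for any $k \geq 3$.  We show that $F_4$ and $F_6$ are almost linear.

\begin{thm} \label{thm:disk}
  Let $k=4$ or $6$.  For every $\epsi>0$, a PL triangulation of $S^k$ of type $L$ with $V$ simplices extends to a PL triangulation of $D^{k+1}$ of type $L'(L)$ with at most $C(L,\epsi)V^{1+\epsi}$ simplices.
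\end{thm}

A filling contains its boundary, so in neither theorem can the exponent be less than $1$.

\subsection{Discussion}
One might try to fill a sphere by simplifying its triangulation with bistellar moves.  For $S^6$ this gives no computable bound at all, by Novikov's theorem that the sphere cannot be recognized.  The fillings of \cite{CDMW,MW}, on the other hand, come from transversality, and nothing is known about their topology.  We start from such a filling and correct its topology by surgery.  The result is identified as a disk only at the end, by the Poincar\'e conjecture, and this identification costs no simplices.  Theorem \ref{thm:arb} rests on the same observation.  We complete a neighborhood of the simplices of high degree to a homotopy sphere, and the cone on that sphere is a manifold, however complicated its triangulation may be.

Both theorems thus come from one statement about surgery, which holds in all odd dimensions.  We write $|K|$ for the number of simplices of a complex $K$.

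\begin{thmA}
  Let $n=2m+1 \geq 5$.  For every $L$ there are constants $L'=L'(n,L)$, $C=C(n,L)$ and $c=c(n)$ with the following property.

  Let $W$ be a compact oriented triangulated PL $n$-manifold of type $L$.  Let $X$ be either $W$ or $W \cup_\partial N$, where $N$ is a compact triangulated PL manifold, with no bound on its geometry, such that $\partial N=\partial W$ and the pair $(N,\partial N)$ is $m$-connected.  Put $V=|X|$.  Then one can replace $W$ by an oriented manifold $W'$ of type $L'$, with the same triangulated boundary and with
  \[|W'| \leq CV(\log V)^{n+2},\]
  so that the resulting manifold $X'$ is simply connected and:
  \begin{enumerate}[(a)]
  \item For every field $\FF$, we have $b_j(X';\FF) \leq c$ for $j<m$, and
    $b_m(X';\FF) \leq \tfrac12 b_m(\partial X;\FF)+c$.
  \item If $n \leq 7$ and $W$ is spin, then $X'$ is a homotopy sphere when $\partial X$ is empty, and is contractible when $\partial X$ is an integral homology sphere.
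  \end{enumerate}
\end{thmA}

Below the middle dimension, the proof uses a variant of Berdnikov's parsimonious cones \cite{Berd}.  The difficulty is in the middle dimension.  There the homology has roughly $V$ generators and torsion of exponential order.  The classical argument \cite{KM,Wall} removes it by surgeries along well-chosen homology classes, and these classes may involve all the generators, with very large coefficients.  We show that one never needs to look at more than four handles at a time.  Poincar\'e duality guarantees that, modulo each prime, some class on those four handles is useful.  A sieve then gives a single class, with polynomially bounded coefficients, which is useful modulo all primes at once.  Sieving for small multipliers is a known device in computer algebra; see Storjohann \cite{Stor}.

There is other work on the size of related constructions.  Attie \cite{Attie} develops surgery for open manifolds of bounded geometry, and Freedman and Hastings \cite{FH} build manifolds of bounded geometry from sparse chain complexes.  For arbitrary triangulations, \cite{LW,CL,Lim} give bordisms of linear size over certain groups.  The far end of those bordisms maps trivially to the classifying space, but it is not filled.

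We do not remove the $\epsi$, so Gromov's linear conjecture remains open.  We also prove nothing about arbitrary triangulations in even dimensions or beyond dimension $7$.  Some restriction in Theorem \ref{thm:disk} is necessary, since its conclusion is false for $k=7$ \cite[Theorem 2.2]{MW}.  In our proof, the condition $n \leq 7$ keeps Pontryagin classes out of the range of dimensions in which we do surgery.

\subsection{Overview of proof}
The Main Theorem is proved in four steps.
\begin{enumerate}
\item Embed $W$ in a contractible complex of bounded geometry with $O(V(\log V)^{n+1})$ simplices.
\item Use this complex as a pattern for surgery below the middle dimension.  After this, the unwanted part of $H_m$ is generated by disjoint $m$-spheres of bounded size.
\item String these spheres into a chain and remove a neighborhood of it.  Then fill the cavity back in from one end, one handle at a time.  Before attaching each handle, apply a homeomorphism of logarithmic complexity to a connected sum of four copies of $S^m \times S^m$.
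\item When three handles remain, finish with a single homeomorphism of linear complexity.
\end{enumerate}
Section \ref{S:cor} deduces the applications.  Sections \ref{S:cone} and \ref{S:below} carry out steps (1) and (2).  Section \ref{S:middle} contains the algebra for steps (3) and (4), which are completed in \S\ref{S:end}.

\subsection{Notation}
All manifolds, maps and triangulations are PL.  We write $K*K'$ for the join, $cK$ for the cone, and $\bs K$ for the barycentric subdivision.  Implicit constants depend on the dimension and on $L$, and also on $\epsi$ when it appears.

We call a construction \emph{bounded} if, over all of its inputs, the complexes it produces have uniformly bounded geometry, and for each $R$ only finitely many isomorphism types of balls of radius $R$ occur.  A ball is taken together with all the data it carries: subpolyhedra, spin structures, maps to fixed polyhedra, and bundle isomorphisms.  For a map or homotopy between two varying complexes, we also require that the image and the preimage of each simplex meet boundedly many simplices.  We use three elementary facts.
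\begin{enumerate}[(B1)]
\item Suppose that near each simplex we must choose some PL data, and that a valid choice exists within a bounded distance and depends only on the data there.  Making the choice once for each isomorphism type gives a bounded construction.  The same holds if nearby choices must be compatible, provided that every compatible partial choice can be continued.  In that case we color the simplices with boundedly many colors, so that simplices of the same color are far apart, and treat one color at a time.
\item A bounded family of subpolyhedra becomes a family of subcomplexes after a bounded subdivision.  Its derived neighborhoods are then bounded.
\item Every triangulation of the boundary of a compact manifold extends over the manifold, with the boundary as a full subcomplex.  Also, $K$ and a bounded subdivision of $K$ are the two ends of a bounded triangulation of $K \times I$, obtained by coning the cells $\sigma \times I$ in order of dimension.
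\end{enumerate}
By (B3) we may pass to bounded subdivisions freely and restore the boundary triangulation with a collar.  We also insert collars, without comment, where they are needed to make a gluing simplicial.

\section{Examples and corollaries} \label{S:cor}

\subsection{Fillings with minimal homology}
Write $b(\,\cdot\,;\FF)$ for the sum of the Betti numbers.  If $W$ is an oriented filling of $M$, then by duality the image of $H_*(M;\FF)$ in $H_*(W;\FF)$ has dimension $\frac12 b(M;\FF)$.  Hence $b(W;\FF) \geq \frac12 b(M;\FF)$.  In even dimensions one filling comes close to both this bound and the linear bound on volume.

\begin{cor}
  Let $k \geq 4$ be even, and let $M$ be a closed oriented null-bordant $k$-manifold of type $L$ with $V$ simplices.  For every $\epsi>0$, $M$ has a simply connected oriented filling $W$ of type $L'(k,L)$ with $O(V^{1+\epsi})$ simplices such that, for every field $\FF$,
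  \[b(W;\FF) \leq \tfrac12 b(M;\FF)+c(k).\]
\end{cor}
\begin{proof}
  Let $k=2m$.  Apply the Main Theorem to the filling given by \cite{MW}, and call the result $W$.  Let $\rho_j$ be the rank of $H_j(W;\FF) \to H_j(W,M;\FF)$, so that $b(W)=\frac12 b(M)+\sum_j \rho_j$.  By duality, $\rho_j=\rho_{k+1-j}$ and $\rho_m=b_m(W)-\frac12 b_m(M)$.  Part (a) therefore bounds every $\rho_j$.
\end{proof}

\subsection{Spheres and homology spheres}
To use part (b) we need a spin filling to start from.  In Appendix \ref{S:spin} we deduce the following from the oriented theorem of \cite{MW}.

\begin{prop} \label{prop:spin}
  Let $k$ be even, and let $M$ be a closed spin $k$-manifold of type $L$ with $V$ simplices which bounds a spin manifold.  For every $\epsi>0$, it bounds a spin manifold of type $L'(k,L)$ with $O(V^{1+\epsi})$ simplices.
\end{prop}

We obtain a quantitative form of Kervaire's theorem \cite{Ker} that homology spheres bound contractible manifolds.

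\begin{cor} \label{cor:contractible}
  Let $k=4$ or $6$.  An integral homology $k$-sphere of type $L$ with $V$ simplices bounds a contractible manifold of type $L'(L)$ with $O(V^{1+\epsi})$ simplices, for every $\epsi>0$.
\end{cor}
\begin{proof}
  A homology sphere is spin.  It bounds a spin manifold, since the spin bordism group is detected by the signature in dimension $4$ and vanishes in dimension $6$.  Apply Proposition \ref{prop:spin}, and then part (b) of the Main Theorem with $X=W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disk}]
  Coning off the boundary of the contractible filling gives a homotopy sphere of dimension $5$ or $7$, which is a PL sphere.  The filling is the closed complement of a PL ball in this sphere, so it is a PL ball.
\end{proof}

Deleting an interior simplex from the filling in Corollary \ref{cor:contractible} shows that every homotopy $4$-sphere of bounded geometry is joined to $\partial\Delta^5$ by an $h$-cobordism of almost linear size, whether or not it is standard.

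\subsection{Arbitrary triangulations}
We first confine the unbounded geometry to codimension $4$.  This follows the strategy of Gromov used in \cite[Corollary 2.1]{MW}.

\begin{lem} \label{lem:codim4}
  Let $M$ be a closed triangulated $n$-manifold with $V$ simplices, $n \geq 5$.  There is a triangulation of $M \times I$ with $O(V)$ simplices which is the given one on $M \times 0$, and in which $M \times 1=N \cup M_0$.  Here $N$ is a regular neighborhood of a complex of dimension $n-4$, and its closed complement $M_0$ has bounded geometry of a type depending only on $n$.
\end{lem}
\begin{proof}
  Pass to $\bs M$.  The star of the barycenter of an $(n-2)$-simplex $\sigma$ is $\bs(\partial\sigma)*cZ_\sigma$, with $Z_\sigma$ a circle.  Replace $cZ_\sigma$ by a disk of bounded geometry with $O(|Z_\sigma|)$ simplices.  Now the new vertices, and the barycenters of simplices of dimension $n-1$ and $n$, have bounded degree.  So the star of the barycenter of an $(n-3)$-simplex $\tau$ has become $\bs(\partial\tau)*cS_\tau$, with $S_\tau$ a $2$-sphere of bounded geometry.  Such a sphere bounds a ball of bounded geometry with $O(|S_\tau|)$ simplices; see \cite{GrPC} and \cite[proof of Corollary 2.1]{MW}.  Replace $cS_\tau$ by this ball.

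  In each replacement, the old and the new piece together form an $n$-sphere.  Attaching the cone on this sphere along the old piece realizes the replacement by a product cobordism.  These cones have $O(V)$ simplices in total.

  In the resulting triangulation, let $P$ be the subdivided $(n-4)$-skeleton of $M$.  It is a full subcomplex, and every vertex outside $P$ has bounded degree.  Subdivide barycentrically once more and let $N$ be the simplicial neighborhood of $P$.  Each vertex of $M_0$ is the barycenter of a simplex that has a vertex outside $P$, so it has bounded degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arb}]
  Let $n=2m+1 \in \{5,7\}$.  By Lemma \ref{lem:codim4} we may assume that $M=N \cup M_0$.  The spine of $N$ has codimension $4$, so $(N,\partial N)$ is $3$-connected, and in particular $m$-connected.  Moreover $N$ is spin: for $n=7$ by hypothesis, and for $n=5$ because it is oriented and homotopy equivalent to a graph.

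  Thus $\partial N$ is a spin boundary, and it has bounded geometry.  Proposition \ref{prop:spin} gives a spin filling $W$ of $\partial N$ of bounded geometry and almost linear size.  Apply the Main Theorem to $X=W \cup N$.  We get a manifold $W'$ of bounded geometry and almost linear size such that $W' \cup N$ is a homotopy sphere, and hence a PL sphere.

  The cone on $W' \cup N$ is therefore a ball.  Attach it to $M \times I$ along $N \times 1$.  This gives an oriented cobordism of almost linear size from $M$ to $M_0 \cup W'$.  The latter manifold has bounded geometry, and it is null-bordant because $M$ is; for $n=7$ all closed oriented manifolds are.  Fill it using \cite{MW}.  A composition of bounds of the form $O(V^{1+\epsi})$, with $\epsi$ arbitrary, is again such a bound.
\end{proof}

\section{Efficient contractible complexes} \label{S:cone}

The following lemma implements step (1).  It is a variant of Berdnikov's theorem \cite[Theorem 0.1]{Berd}.  We need the complex itself rather than its homotopy type, so we include a proof.

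\begin{lem} \label{lem:cone}
  Let $K$ be an $n$-dimensional complex of type $L$ with $V \geq 2$ simplices.  Then a bounded subdivision of $K$ is a subcomplex of a contractible complex $Z$ of bounded geometry with $|Z|=O(V(\log V)^{n+1})$.
\end{lem}
\begin{proof}
  After a barycentric subdivision, the vertices of $K$ are colored $0,\ldots,n$, with adjacent vertices colored differently.  Assign to the vertices distinct leaves of a rooted binary tree $T$ of depth $\ell$, where $2 \leq \ell=O(\log V)$.

  Realize the cone on $K$ as the union of the cubes $[0,\ell]^\sigma$, where $\sigma$ runs over the simplices of $K$ and there is one coordinate $x_v$ for each vertex $v$ of $\sigma$.  Divide it into unit cubes.  Define a cubical map $\Phi$ from the cone to $T^{n+1}$ as follows.  If $\sigma$ has a vertex $v$ of color $i$, the $i$th coordinate of $\Phi(x)$ is the point at distance $x_v$ from the root on the path to the leaf of $v$.  Otherwise it is the root.

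  The image $Z_0$ of $\Phi$ has bounded geometry, since it is a subcomplex of $T^{n+1}$.  It is contractible, since it is preserved by moving all coordinates toward the root at unit speed.

  Now consider the shell $A=\{1 \leq \max_v x_v \leq \ell\}$ in the cone.  A point with $x_v \geq 1$ lies only in cubes $[0,\ell]^\sigma$ with $v \in \sigma$, so $A$ has bounded geometry.  Its inner end $\{\max_v x_v=1\}$ is a bounded subdivision of $K$.  On its outer end $A_\ell=\{\max_v x_v=\ell\}$, the map $\Phi$ is boundedly many to one.  Indeed, some coordinate of $\Phi(x)$ is a leaf, which determines a vertex of $\sigma$, and $\Phi$ is injective on each $[0,\ell]^\sigma$.

  Let $Z$ be the barycentric subdivision of the union of $A$ and the mapping cylinder of $\Phi:A_\ell \to Z_0$.  It has bounded geometry, has $O(V\ell^{n+1})$ simplices, and deformation retracts to $Z_0$.
\end{proof}

\section{Surgery below the middle dimension} \label{S:below}

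In this section we carry out step (2).  The surgeries are the usual ones \cite{Wall,Kreck}.  What matters is that they can be done in boundedly many rounds, each of which is a bounded construction.

Let $\mathbf B$ be the classifying space for stable spin PL bundles if we are in the situation of part (b) of the Main Theorem, and for stable oriented PL bundles otherwise.  It is simply connected with finitely generated homotopy groups, so we can fix a finite complex $B$ with an $(n+2)$-connected map $B \to \mathbf B$.  Let $\xi$ be the induced bundle.  In the spin case, $B$ is $3$-connected.

A \emph{$B$-structure} on a manifold is a map $f$ to $B$ together with a stable trivialization of $\tau \oplus f^*\xi$, where $\tau$ is the tangent microbundle.  The manifold $W$ has a bounded $B$-structure.  To see this, lift its orientation or spin structure to $B$ one skeleton at a time.  The homotopy fiber of $B \to \mathbf B$ is $(n+1)$-connected, so any lift over the boundary of a simplex extends over the simplex, and (B1) applies.

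\begin{prop} \label{prop:below}
  There is a simply connected oriented manifold $W_*$ of bounded geometry, with $\partial W_*=\partial W$ and $|W_*|=O(V(\log V)^{n+1})$, and a bounded family of disjoint $m$-spheres of bounded size in its interior, such that:
  \begin{enumerate}[(i)]
  \item Each sphere has a neighborhood $S^m \times D^{m+1}$.
  \item $H_j(W_*) \cong H_j(B)$ for $j<m$.
  \item The quotient of $H_m(W_*)$ by the classes of the spheres is isomorphic to $H_m(B)$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Let $Z \supset W$ be given by Lemma \ref{lem:cone}, and embed $W$ in $Q=Z \times B$ as the graph of $f$.  By (B2) we may take $W$ to be a subcomplex.  The projection $\pi:Q \to B$ is a homotopy equivalence extending $f$.  Let $Q_j$ be the union of $W$ and the $j$-skeleton of $Q$.

  For $j=-1,\ldots,m$ we construct the following bounded data:
  \begin{itemize}
  \item a cobordism $T_j$ rel boundary from $W$ to a manifold $W_j$, with a $B$-structure extending that of $W$, and with one $i$-handle for each $i$-simplex of $Q_j$ not in $W$;
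  \item a homotopy equivalence $h_j:Q_j \to T_j$ which is the identity on $W$;
  \item a homotopy rel $W$ from $\pi|_{Q_j}$ to the composition of $h_j$ with the structure map $T_j \to B$.
  \end{itemize}
  We start with $T_{-1}=W \times I$.

  Given the data for $j$, let $\sigma$ be a $(j+1)$-simplex of $Q$ not in $W$.  The cobordism $T_j$ is a stack of layers, one for each $i \leq j$.  The $i$th layer consists of $W_{i-1} \times I$ and disjoint $i$-handles of bounded size.  The complement of the cores of these handles, extended down through the collar, deformation retracts to $W_i$, moving each point a bounded distance.  Since $i+j<n+1$, the map $h_j|_{\partial\sigma}$ can be pushed off these cores, one layer after another.  It is therefore homotopic, within a bounded distance, to a map into the interior of $W_j$.  Since $2j<n$, arbitrarily small further homotopies turn these maps, for all $\sigma$, into disjoint embeddings.  By (B1), the embeddings and the homotopies can be chosen to be bounded.

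  These homotopies and $\pi|_\sigma$ give a nullhomotopy in $B$ of each embedded sphere.  By \cite[Theorem 1.1]{Wall}, the nullhomotopy determines a thickening $S^j \times D^{n-j}$ of the sphere such that the $B$-structure extends, compatibly with the nullhomotopy, over a handle attached there.  The thickening and the extension depend only on data near the sphere, so (B1) applies again.

  If $j<m$, attach these handles to obtain $T_{j+1}$.  Extend $h_j$ by mapping $\sigma$ to the track of the homotopy followed by the core of its handle.  Corresponding cells have homotopic attaching maps, so $h_{j+1}$ is a homotopy equivalence.

  If $j=m$, keep the spheres but attach no handles, and put $W_*=W_m$.  Turned upside down, $T_m$ is obtained from $W_*$ by attaching handles of index at least $n+1-m=m+2$.  So $W_*$ has the same fundamental group as $Q_m$, and the same homology in degrees at most $m$.  Under this identification the spheres correspond to the boundaries of the cells of $Q_{m+1}$ not in $Q_m$.  Since $Q \simeq B$ and $m \geq 2$, the conclusions follow.  The size of $W_*$ is $O(|Q|)$.
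\end{proof}

\section{The middle dimension} \label{S:middle}

\subsection{Homeomorphisms of connected sums}
Let $\Sigma_t$ be the connected sum of $t$ copies of $S^m \times S^m$, with an open ball removed.  The group $\Lambda_t=H_m(\Sigma_t)$ carries the $(-1)^m$-symmetric intersection form $\omega$.  It has a standard basis $e_1,f_1,\ldots,e_t,f_t$, with
\[\omega(e_i,f_j)=\delta_{ij}, \qquad \omega(e_i,e_j)=\omega(f_i,f_j)=0.\]
Let $E_t$ be the group of isometries generated by $GL_t(\ZZ)$, acting on the $e_i$ and dually on the $f_i$, and by the \emph{swaps} $e_i \mapsto f_i$, $f_i \mapsto (-1)^me_i$.  We use the following known results.
\begin{enumerate}[(R1)]
\item Every element of $E_t$ is induced by a homeomorphism of $\Sigma_t$ fixing the boundary.  For $m=2$ and $3$, so is every isometry of $\Lambda_t$.  See \cite[Theorem 2]{Wall4} for $m=2$, and \cite{WallH,KreckI} for $m \geq 3$.
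\item In $SL_4(\ZZ)$, $Sp_6(\ZZ)$ and $O(3,3;\ZZ)$, a matrix with entries at most $H$ in absolute value, $H \geq 2$, has word length $O(\log H)$.  This is a case of the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}.
\item Given $s$ primes and one residue class modulo each, some nonnegative integer of size $O(s^3)$ lies in none of these classes.  By the Chinese remainder theorem, this follows from Iwaniec's bound $O((s\log s)^2)$ on Jacobsthal's function \cite{Iwa}.
\end{enumerate}

Suppose that $i \neq j$, $x \in \{e_i,f_i\}$, $y \in \{e_j,f_j\}$ and $a \in \ZZ$.  Conjugating an elementary matrix by swaps gives an element of $E_4$ which sends $x$ to $x+ay$ and fixes all basis vectors other than $x$ and the partner of $y$.  We call it a \emph{transvection}.  By (R2), its word length is $O(\log(2+|a|))$.

In the rest of this section, $Y$ is a compact oriented triangulated $n$-manifold, with no bound on its geometry.  Its boundary contains a copy of $\Sigma_t$ whose triangulation and basis come from a fixed finite list.  Two cycles in $\partial Y$ which both bound in $Y$ have intersection number zero.  Hence:
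\begin{equation} \label{eq:iso}
  \text{for every field $\FF$, the form $\omega$ vanishes on the kernel of }\Lambda_t \otimes \FF \to H_m(Y;\FF).
\end{equation}

\subsection{Four handles are enough}
The next lemma is the key step of the proof.

\begin{lem} \label{lem:window}
  If $t=4$, there is an element $\gamma \in E_4$ of word length $O(\log|Y|)$ such that $\gamma e_1$ is nonzero in $H_m(Y;\FF)$ for every field $\FF$.
\end{lem}
\begin{proof}
  We change the basis several times by elements of $E_4$, keeping the names $e_i,f_i$.

  First we arrange, using swaps, that $e_1,\ldots,e_4$ are independent in $H_m(Y;\QQ)$.  Suppose that $e_1,\ldots,e_{i-1}$ are independent, but that both $e_i$ and $f_i$ depend on them.  Then $e_i-u$ and $f_i-u'$ vanish in $H_m(Y;\QQ)$ for some $u,u'$ in the span of $e_1,\ldots,e_{i-1}$.  But $\omega(e_i-u,f_i-u')=1$, contradicting \eqref{eq:iso}.

  Next apply the transvections $f_1 \mapsto f_1+\lambda e_3$ and $f_2 \mapsto f_2+\lambda e_4$.  In the fourth exterior power of $H_m(Y;\QQ)$, the element
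  \[e_1 \wedge e_2 \wedge (f_1+\lambda e_3) \wedge (f_2+\lambda e_4)\]
  is a quadratic polynomial in $\lambda$ with nonzero leading coefficient.  It is therefore nonzero for some $\lambda \in \{0,1,2\}$.  So after a change of basis of bounded word length, $e_1,f_1,e_2,f_2$ are independent in $H_m(Y;\QQ)$.

  Let $A$ be the quotient of $H_m(Y;\ZZ)$ by these four classes, and let $\mathcal P$ be the set of primes dividing the order of its torsion subgroup.  The group $A$ is the $m$th homology of the simplicial chain complex of $Y$, with four columns of bounded length added to the matrix of $\partial_{m+1}$.  The order of its torsion subgroup divides every nonzero minor of maximal size of this matrix.  Every column has bounded length, so by Hadamard's inequality this order is $e^{O(|Y|)}$.  Thus $\mathcal P$ has $O(|Y|)$ elements.

  If $p \notin \mathcal P$, then $\operatorname{Tor}(A,\FF_p)=0$, so the four classes remain independent in $H_m(Y;\ZZ) \otimes \FF_p \subseteq H_m(Y;\FF_p)$.  Every primitive integer combination of them is then nonzero over $\FF_p$, as well as over $\QQ$.  It remains to deal with the primes in $\mathcal P$.

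  For $p \in \mathcal P$ such that $e_2 \neq 0$ in $H_m(Y;\FF_p)$, the class $e_1+ae_2$ vanishes there for at most one residue $a$ modulo $p$.  By (R3), choose $a=O(|Y|^3)$ avoiding all these residues.  The corresponding transvection replaces $e_1$ and $f_2$ by
  \[e'=e_1+ae_2, \qquad f'=f_2-af_1.\]
  We claim that for $p \in \mathcal P$, the classes $e'$ and $f'$ do not both vanish in $H_m(Y;\FF_p)$.  Indeed, if $e'$ vanishes, then so does $e_2$, by the choice of $a$.  Since $\omega(e_2,f')=1$, it follows from \eqref{eq:iso} that $f'$ does not.

  Consequently, for each $p \in \mathcal P$, the class $e'+bf'$ vanishes in $H_m(Y;\FF_p)$ for at most one residue $b$.  Choose $b=O(|Y|^3)$ avoiding these residues, and apply the transvection $e' \mapsto e'+bf'$.  The first basis vector is now
  \[e_1+ae_2+bf_2-abf_1,\]
  which is nonzero over every prime field, and hence over every field.  The last two transvections have word length $O(\log|Y|)$.
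\end{proof}

\subsection{The last three handles}

\begin{lem} \label{lem:last}
  Let $m \in \{2,3\}$ and $t=3$.  Suppose that $H_m(Y;\ZZ) \cong \ZZ^3$ and that $\Lambda_3$ maps onto it.  Then there is an isometry $\gamma$ of $\Lambda_3$, of word length $O(|Y|)$, such that $\gamma e_1,\gamma e_2,\gamma e_3$ form a basis of $H_m(Y;\ZZ)$.
\end{lem}
\begin{proof}
  The kernel $G$ of $\Lambda_3 \to H_m(Y;\ZZ)$ is a direct summand of rank $3$, and $\omega$ vanishes on it.  It suffices to find $\gamma$ taking the span of the $f_i$ to $G$.

  Add to the matrix of $\partial_{m+1}$ six columns representing the basis of $\Lambda_3$.  Then $G \otimes \QQ$ is the projection of the kernel of this matrix to the six new coordinates.  By Cramer's rule and Hadamard's inequality, it is spanned by integer vectors with entries at most $H=e^{O(|Y|)}$.

  Take a primitive vector $v \in G$ with entries at most $H$.  We move it to $f_1$ by an isometry with entries $H^{O(1)}$.  Recall that an integer vector can be moved to a multiple of a basis vector by a unimodular matrix whose entries are polynomial in its own.  So it is enough to move $v$ into the span of the $e_i$ or of the $f_i$.  If $m=3$, apply an element of $SL_2(\ZZ)$ to each pair $e_i,f_i$.  If $m=2$, use $GL_3(\ZZ)$, and then $GL_2(\ZZ)$ on the indices $2$ and $3$, to bring $v$ to the form $ae_1+b_1f_1+b_2f_2$.  Since $\omega(v,v)=0$, we have $ab_1=0$.  If $a=0$ we are done, and if $b_1=0$ we swap the second pair.

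  Once $f_1 \in G$, we have $G=\ZZ f_1 \oplus G'$, with $G'$ in the span of the other two pairs and again rationally spanned by vectors with entries $H^{O(1)}$.  Repeating the argument twice gives $\gamma$ with entries $H^{O(1)}$.  By (R2), its word length is $O(|Y|)$.
\end{proof}

\section{Completing the proof} \label{S:end}

We now carry out steps (3) and (4).

\begin{proof}[Proof of the Main Theorem]
  Replace $W$ by the manifold $W_*$ of Proposition \ref{prop:below}, and let $X_*$ be the result of making this replacement in $X$.  The pair $(X_*,W_*)$ is $m$-connected.  So $X_*$ is simply connected, $H_j(X_*) \cong H_j(B)$ for $j<m$, and the quotient of $H_m(X_*)$ by the spheres is a quotient of $H_m(B)$.

  \smallskip
  \emph{The cavity.}
  Walk around a spanning tree of the $1$-skeleton of $W_*$, traversing each edge twice.  At each step add a small trivial $m$-sphere to our family, and list each of the original spheres when the walk first passes it.  This gives a bounded family $S_1,\ldots,S_r$, with $3 \leq r=O(|W_*|)$, in which consecutive spheres are a bounded distance apart.  Join consecutive spheres by arcs of bounded length.  By general position and (B1), we may take the arcs to be disjoint, to meet the spheres only at their ends, and to form a bounded family.

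  Let $U$ be a derived neighborhood of the spheres and arcs.  It is a boundary connected sum of $r$ copies of $S^m \times D^{m+1}$.  Cut $\partial U$ along a $(2m-1)$-sphere around each arc, and cut off a small ball at each end.  Then $\partial U$ is a chain consisting of a ball, $r$ twice-punctured copies of $S^m \times S^m$, and another ball.  Each piece has bounded size.

  Put $Y_0=X_* \setminus \Int U$.  The spine of $U$ has codimension $m+1$, so $Y_0$ is simply connected and $H_j(Y_0) \cong H_j(B)$ for $j<m$.  For any field $\FF$, the image of $H_m(\partial Y_0;\FF)$ in $H_m(Y_0;\FF)$ has dimension $\frac12 b_m(\partial Y_0;\FF)$, by duality.  By the Mayer--Vietoris sequence, the cokernel of $H_m(\partial U;\FF) \to H_m(Y_0;\FF)$ is isomorphic to that of $H_m(U;\FF) \to H_m(X_*;\FF)$.  The latter has dimension at most $b_m(B;\FF)$, by the universal coefficient theorem.  Therefore
  \begin{equation} \label{eq:start}
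    b_m(Y_0;\FF) \leq r+\tfrac12 b_m(\partial X;\FF)+b_m(B;\FF).
  \end{equation}

  \smallskip
  \emph{Three moves.}
  We fill the cavity by gluing blocks to its wall.  Let $Y$ denote the manifold built so far.  Only finitely many triangulated spheres occur as cuts.  For each such sphere $S$ and each $t \leq 4$, fix a triangulation $\Sigma_t(S)$ of $\Sigma_t$ which has $S$ as its boundary and as a full subcomplex.

  At every stage the wall is a chain.  Its first piece, the \emph{head}, is some $\Sigma_t(S)$; we arrange this at the start by gluing a ball to the first piece.  The head is followed by twice-punctured copies of $S^m \times S^m$ and cylinders $S^{2m-1} \times I$, and the last piece is a ball.  The moves are:
  \begin{itemize}
  \item \emph{Absorb.}  The union of the head and the next piece is homeomorphic to $\Sigma_{t'}$, where $t'=t$ or $t+1$.  Let $S'$ be its boundary.  Glue to this union a copy of $\Sigma_{t'} \times I$ with its side collapsed to $S'$, triangulated so that the new head is $\Sigma_{t'}(S')$.
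  \item \emph{Twist.}  Fix a finite symmetric generating set of $E_4$, and, when $m \leq 3$, of the isometry group of $\Lambda_3$.  Realize each generator by a homeomorphism, using (R1).  Glue to the head the mapping cylinder of one of these homeomorphisms, triangulated with $\Sigma_t(S)$ at both ends.  The far end is the new head, and the side $S \times I$ becomes the next piece of the chain.  The basis of the head changes by the chosen generator.
  \item \emph{Kill.}  If $t=4$, attach an $(m+1)$-handle along the standard sphere representing $e_1$, followed by a collar with collapsed side, so that the new head is $\Sigma_3(S)$.
  \end{itemize}
  By (B3), each block has a triangulation with the prescribed boundary.  Only finitely many blocks are needed, and we fix a triangulation of each.  The first two moves do not change the homotopy type of $Y$, and the third attaches an $(m+1)$-cell.

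  \smallskip
  \emph{Filling the cavity.}
  Absorb the first three copies of $S^m \times S^m$.  Then repeat the following $r-3$ times.  Absorb one more copy, so that $t=4$.  Perform the twists which spell out the element $\gamma$ of Lemma \ref{lem:window}.  Kill $e_1$.  Finally, absorb all the cylinders created by the twists.

  The class killed is nonzero over every field.  So each repetition lowers $b_m(Y;\FF)$ by one for all $\FF$ at once, and it leaves the fundamental group and the lower homology unchanged.  At the end, \eqref{eq:start} gives
  \begin{equation} \label{eq:end}
    b_m(Y;\FF) \leq 3+\tfrac12 b_m(\partial X;\FF)+b_m(B;\FF).
  \end{equation}
  The wall now consists of a head with $t=3$ and a ball.  Close the cavity with a fixed triangulation of the standard handlebody in which $e_1,e_2,e_3$ bound.  This attaches cells of dimension at least $m+1$, so the resulting manifold $X'$ satisfies (a).

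  In case (b) we take one more step before closing the cavity.  Here $m \leq 3$ and $B$ is $3$-connected, so $Y$ is $(m-1)$-connected and \eqref{eq:end} reads $b_m(Y;\FF) \leq 3$.  By \eqref{eq:iso}, the image of $\Lambda_3 \otimes \FF$ has dimension at least $3$.  Since this holds for every field, $H_m(Y;\ZZ) \cong \ZZ^3$ and $\Lambda_3$ maps onto it.  Perform the twists which spell out the element given by Lemma \ref{lem:last}, absorb the cylinders, and then glue in the handlebody.  Now $X'$ is $m$-connected.  By duality, it is a homotopy sphere if it is closed, and it is contractible if its boundary is a homology sphere.

  \smallskip
  \emph{Estimates.}
  All modifications took place in the interior of $W_*$; let $W'$ be the result.  A vertex gains new simplices only when a block is glued along it.  If it lies in the interior of the gluing region, it then leaves the wall for good.  Otherwise it lies on a cut sphere.  In our sequence of moves, each cut sphere is the boundary of the head during boundedly many moves before it is absorbed.  So $W'$ has bounded geometry, of a type depending only on $n$ and $L$.

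  Let $y$ be the size of $Y$ after the $r-3$ repetitions.  Each repetition used $O(\log y)$ blocks, so $y \leq C|X_*|+Cr\log y$.  As $r=O(|X_*|)$, we get $y=O(|X_*|\log|X_*|)$.  The last step uses $O(y)$ blocks.  Since $|X_*|=O(V(\log V)^{n+1})$, the total is $O(V(\log V)^{n+2})$.
\end{proof}

\appendix
\section{From oriented to spin fillings} \label{S:spin}

We prove Proposition \ref{prop:spin}.  The only property of spin structures we use is that the relative groups $\Omega_j^{\mathrm{or},\mathrm{spin}}$, the PL bordism groups of oriented manifolds with spin boundary, are finite.  They are finitely generated, and the two bordism theories agree rationally.  The principle that finite obstruction groups cost only a constant is familiar from \cite{CDMW}.  The argument below imitates the construction of a minimal Kan complex.

Let $A$ be a compact oriented manifold with a spin structure on its boundary.  A \emph{spin completion} of $A$ is a pair $(E,R)$, where $R$ is a spin filling of $\partial A$ and $E$ is an oriented filling of $A \cup R$.  Two completions are \emph{equivalent} if they are bordant rel $A$, by an oriented bordism of $E$ which restricts to a spin bordism of $R$.  Gluing two completions along $A$ gives an element of the relative group, which vanishes exactly when they are equivalent.  These difference elements are additive.  So $A$ has finitely many completions up to equivalence.

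\begin{proof}[Proof of Proposition \ref{prop:spin}]
  By \cite{MW}, $M$ has an oriented filling $W$ of bounded geometry with $O(V^{1+\epsi})$ simplices.  Let $R$ be any spin filling of $M$.  The oriented bordism group in the odd dimension $k+1$ is finite.  So after adding to $W$ a closed manifold from a finite list, we may assume that $W \cup R$ bounds an oriented manifold $E$.  We have no control over $R$ or $E$, and we will modify them.

  Let $Z \supset W$ be the contractible complex of Lemma \ref{lem:cone}.  Extend the inclusion of $W$ to a map $E \to Z$, and make it simplicial by relative simplicial approximation.  For a simplex $\sigma$ of $Z$, let $E_\sigma$ be the preimage of the dual cone of $\sigma$, and put $W_\sigma=E_\sigma \cap W$ and $R_\sigma=E_\sigma \cap R$.  By simplicial transversality \cite{Cohen,BRS}, $E_\sigma$ is a possibly empty submanifold of codimension $\dim\sigma$, and
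  \[\partial E_\sigma=A_\sigma \cup R_\sigma, \qquad\text{where } A_\sigma=W_\sigma \cup \bigcup_{\tau \supsetneq \sigma} E_\tau.\]
  Away from $A_\sigma$ it has a neighborhood $E_\sigma \times \sigma$, on which the decomposition is pulled back from the decomposition of $\sigma$ into dual cones.  In particular, $(E_\sigma,R_\sigma)$ is a spin completion of $A_\sigma$.  From now on we keep only this decomposition, and forget the map.

  We arrange, by downward induction on $i=\dim\sigma$, that each $(E_\sigma,R_\sigma)$, with its faces and spin structure, belongs to a finite list depending only on $k$ and $L$.  Suppose this is done in dimensions greater than $i$.  Then $A_\sigma$ is assembled from a dual cell of $W$ and boundedly many pieces already on the list.  So it has finitely many possible types, including the spin structure on its boundary.  For each type, fix a triangulated representative of each equivalence class of completions, extending the triangulation of $A_\sigma$.

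  Let $H$ be a bordism rel $A_\sigma$ from $E_\sigma$ to its representative $\bar E_\sigma$.  Leaving a collar of $A_\sigma$ in place, cut out $E_\sigma \times \sigma$ and glue in
  \[(\bar E_\sigma \times \sigma) \cup (H \times \partial\sigma).\]
  Decompose the new part by pulling back the dual cones of $\sigma$ and $\partial\sigma$.  The result is again a spin completion of $W$, with a decomposition of the same kind.  The piece $E_\sigma$ has been replaced by $\bar E_\sigma$, and the only other pieces that change are those indexed by proper faces of $\sigma$.  So we can do this for all $i$-simplices independently, which completes the inductive step.

  At the end, $R$ is a spin filling of $M$ which is the union of the pieces $R_v$, over the vertices $v$ of $Z$.  These come from a finite list, and they meet only when the corresponding vertices are adjacent.  Hence $R$ has bounded geometry, and $|R|=O(|Z|)=O(V^{1+\epsi}(\log V)^{k+2})$.  Since $\epsi$ is arbitrary, this proves the proposition.
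\end{proof}

\begin{thebibliography}{CDMW18}

\bibitem[Att03]{Attie} O.~Attie, \emph{A surgery theory for manifolds of bounded geometry}, arXiv:math/0312017.

\bibitem[Ber22]{Berd} A.~Berdnikov, \emph{Parsimonious cones}, arXiv:2211.14675.

\bibitem[BRS76]{BRS} S.~Buoncristiano, C.~P. Rourke, and B.~J. Sanderson, \emph{A geometric approach to homology theory}, London Math. Soc. Lecture Note Ser. 18, Cambridge Univ. Press, 1976.

\bibitem[CL24]{CL} J.~C. Cha and G.~Lim, \emph{Quantitative bordism over acyclic groups and Cheeger--Gromov $\rho$-invariants}, arXiv:2404.11885.

\bibitem[CDMW18]{CDMW} G.~R. Chambers, D.~Dotterrer, F.~Manin, and S.~Weinberger, \emph{Quantitative null-cobordism}, J. Amer. Math. Soc. \textbf{31} (2018), 1165--1203.

\bibitem[Coh67]{Cohen} M.~M. Cohen, \emph{Simplicial structures and transverse cellularity}, Ann. of Math. \textbf{85} (1967), 218--245.

\bibitem[CT08]{CoTh} F.~Costantino and D.~Thurston, \emph{3-manifolds efficiently bound 4-manifolds}, J. Topol. \textbf{1} (2008), 703--745.

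\bibitem[FH21]{FH} M.~Freedman and M.~B. Hastings, \emph{Building manifolds from quantum codes}, Geom. Funct. Anal. \textbf{31} (2021), 855--894.

\bibitem[Gro96]{GrPC} M.~Gromov, \emph{Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, Functional analysis on the eve of the 21st century, Vol.~II, Progr. Math. 132, Birkh\"auser, 1996, 1--213.

\bibitem[Gro99]{GrQHT} M.~Gromov, \emph{Quantitative homotopy theory}, Prospects in mathematics, Amer. Math. Soc., 1999, 45--49.

\bibitem[Iwa78]{Iwa} H.~Iwaniec, \emph{On the problem of Jacobsthal}, Demonstratio Math. \textbf{11} (1978), 225--231.

\bibitem[Ker69]{Ker} M.~A. Kervaire, \emph{Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. \textbf{144} (1969), 67--72.

\bibitem[KM63]{KM} M.~A. Kervaire and J.~W. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. \textbf{77} (1963), 504--537.

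\bibitem[Kre79]{KreckI} M.~Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, Algebraic topology, Aarhus 1978, Lecture Notes in Math. 763, Springer, 1979, 643--663.

\bibitem[Kre99]{Kreck} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149} (1999), 707--754.

\bibitem[Lim26]{Lim} G.~Lim, \emph{Quantitative asphericalization and Gromov's linear bordism problem}, arXiv:2609.25116.

\bibitem[LW23]{LW} G.~Lim and S.~Weinberger, \emph{Bounds on Cheeger--Gromov invariants and simplicial complexity of triangulated manifolds}, arXiv:2301.08870.

\bibitem[LMR00]{LMR} A.~Lubotzky, S.~Mozes, and M.~S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{91} (2000), 5--53.

\bibitem[MW23]{MW} F.~Manin and S.~Weinberger, \emph{Quantitative PL bordism}, arXiv:2311.16389.

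\bibitem[Sto97]{Stor} A.~Storjohann, \emph{A solution to the extended gcd problem with applications}, Proceedings of ISSAC 1997, ACM, 1997, 109--116.

\bibitem[Wal63]{WallH} C.~T.~C. Wall, \emph{Classification problems in differential topology. II. Diffeomorphisms of handlebodies}, Topology \textbf{2} (1963), 263--272.

\bibitem[Wal64]{Wall4} C.~T.~C. Wall, \emph{Diffeomorphisms of 4-manifolds}, J. London Math. Soc. \textbf{39} (1964), 131--140.

\bibitem[Wal99]{Wall} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., Math. Surveys Monogr. 69, Amer. Math. Soc., 1999.

\end{thebibliography}
\end{document}
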